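\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\H{\mathbb H}
\def\B{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\title[Gevrey regularity at the Kolmogorov scale]{Gevrey regularity at the Kolmogorov scale for stationary solutions of the 3D Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent\textbf{Abstract}:
We study stationary solutions of the periodic three dimensional stochastic Navier--Stokes equations which are limits of Galerkin approximations, for a force bounded in a Gevrey class. To each point of the fluid we attach a length $\rho$ which controls all derivatives of the velocity near that point. For an analytic force, it bounds the local radius of analyticity from below.

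We prove that the mean of $\rho^{-4}$ is comparable to $\eta^{-4}$, where $\eta=(\nu^3/\eps)^{1/4}$ is the Kolmogorov length. There is an additive error $O(\nu^{-2})$, which can be dropped for a nonzero force independent of the velocity. The exponent $4$ cannot be increased. As a consequence, Odasso's bound $\nu^{6+\delta}$ on the uniform dissipation scale becomes $\nu^3$.

The proof yields two deterministic results. Limits of the spectral Galerkin method on the torus satisfy the local energy inequality, and periodic suitable weak solutions have second derivatives in $L^{4/3}$ away from the initial time.

\section*{Introduction}

The subject of this article is the system
\begin{equation}\label{NS0}
dX+\big(-\nu\Delta X+(X,\nabla)X+\nabla p\big)\,dt=\phi(X)\,dW+g(X)\,dt,\qquad \dv X=0,
\end{equation}
for a velocity $X$ with zero mean on the periodic box $D=(0,2\pi)^3$. The viscosity is $\nu\le1$, and the force has a white in time part and a deterministic part. Let $\mu$ be the law at a fixed time of a stationary solution obtained from Galerkin approximations \cite{FG}, and let $\eps=\nu\,\E\int_D|\nabla X|^2$ be its rate of dissipation. Kolmogorov's theory predicts that the flow is smooth below the length $\eta=(\nu^3/\eps)^{1/4}$. When $g=0$, $\eps$ is bounded and the predicted length is $\nu^{3/4}$.

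Odasso \cite{O} proved that $\mu$ is carried by Gevrey functions if the force is bounded in a Gevrey class. His proof uses the Gevrey norms of Foias and Temam \cite{FT} and extends the two dimensional results of \cite{M,S}. For an analytic noise and $g=0$, he deduced that the dissipation scale is at least $\nu^{6+\delta}$, and he pointed out the gap with $\nu^{3/4}$. Later results on the stochastic system include Gevrey regularity of local strong solutions \cite{CM} and bounds on the set of singular times \cite{A}.

For deterministic flows, Doering and Titi \cite{DT} bound the uniform radius of analyticity from below by $\eta^4$. They assume that the solution is regular, and they replace $\eps$ by the supremum in time of the dissipation. Biswas, Jolly, Martinez and Titi \cite{BJMT} obtain $\eta^{59/24}$ on a set of large measure, assuming that Kolmogorov's power law holds.

All these radii are uniform in space, so they are governed by the worst point of the flow. We use instead a local length $\rho$: the largest radius $r$ such that $|\nabla^nX|\le\nu\,n!^{1/\beta}r^{-n-1}$ for all $n\ge1$ on the ball of radius $r$ around the point. Here $\beta\in(0,1]$ is the Gevrey index of the force. Under the hypothesis of \cite{O} and no other, our main result, Theorem \ref{Main}, is
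$$
\eta^{-4}\le\E\int_D\rho^{-4}\,d\xi\le K\big(\eta^{-4}+\nu^{-2}\big).
$$
In this local sense the dissipation scale is the one predicted by Kolmogorov. An example shows that the exponent $4$ is optimal, and that the estimate fails for the minimum of $\rho$ over $D$. For this minimum we obtain the lower bound $\nu^3$ when $g=0$. This improves both estimates in the main theorem of \cite{O}. We do not prove that the Fourier coefficients decay exponentially beyond $\nu^{-3/4}$, and that question remains open.

There are two difficulties. The first is that local arguments need the local energy inequality. It is known for other approximation schemes \cite{CKN,FR,BCI}, including finite elements \cite{Gu}. To our knowledge it was open for the spectral Galerkin method, even without force; see \cite{BCI,BS}. We prove it in Section 2.

The second difficulty is the endpoint. For the unforced equations, Constantin \cite{C} proved $\nabla^2u\in L^{q}$ for $q<4/3$, and Lions \cite{L} reached $L^{4/3,\infty}$. Vasseur \cite{V} and Choi and Vasseur \cite{CV} treated higher derivatives by rescaling along the trajectories of a mollified velocity. Vasseur and Yang \cite{VY} obtained the Lorentz spaces $L^{4/3,q}$, $q>4/3$. Yang \cite{Y} introduced a scale function which controls each derivative, with unspecified constants, and whose inverse is in weak $L^4$. These are the closest earlier results; see \cite{WWWZ} for a recent account.

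We use the moving frame of \cite{V}. We also follow an observation of \cite{VY}: the strong endpoint would follow from a regularity criterion involving only an $L^p$ norm of $\nabla u$ with $p<2$. Lemma \ref{Local} is such a criterion, with $p=9/5$. It allows a force which is white in time, and its conclusion is a Gevrey bound. In particular it gives $\nabla^2u\in L^{4/3}$ in the periodic case (Corollary \ref{Det}).

\section{Notations}

Functions on $D$ are identified with periodic functions on $\R^3$. Let $H$ be the space of divergence free fields in $L^2(D)^3$ with zero mean. Let $\pi$ be the projection onto $H$, with symbol $\pi_k$, and set $A=-\Delta$ and $B(u)=\pi(u\cdot\nabla u)$. The Fourier coefficients $\hat x(k)$ are normalized so that $\norm{x}_{L^2}^2=\sum|\hat x(k)|^2$. The Sobolev spaces $\H^m$ and the Gevrey spaces $G(\alpha,\beta)$, for $\alpha>0$ and $\beta\in(0,1]$, consist of divergence free fields with zero mean and have the norms
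$$
\norm{x}_m^2=\sum_k|k|^{2m}|\hat x(k)|^2,\qquad
\norm{x}_{G(\alpha,\beta)}^2=\sum_k|k|^2e^{2\alpha|k|^\beta}|\hat x(k)|^2 .
$$
We always write $\sigma=1/\beta$. The Euclidean norm of the tensor of $n$-th derivatives is $|\nabla^nx|$. Open balls are denoted by $\B(\xi,r)$, and $\B_r=\B(0,r)$. Since $|k|^n\le(n!\,a^{-n}e^{a|k|^\beta})^\sigma$ for every $a>0$, there is $L_0=L_0(\alpha,\beta)$ such that
\begin{equation}\label{Emb}
\norm{\nabla^nx}_{L^\infty}\le L_0^{n+1}n!^\sigma\norm{x}_{G(\alpha,\beta)},\qquad n\ge0 .
\end{equation}

Let $W$ be a cylindrical Wiener process on a Hilbert space $U$. Let $\phi:H\to\mathcal L_2(U;H)$ and $g:H\to H$ be bounded and measurable. We denote by $P_N$ the projection onto the first $N$ eigenfunctions of $A$, and by $\kappa_N^2$ the $N$-th eigenvalue. Thus $P_N$ commutes with $A$, keeps the modes $|k|<\kappa_N$ and removes the modes $|k|>\kappa_N$. The Galerkin system is
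\begin{equation}\label{Gal}
\begin{aligned}
X_N(t)&=X_N(0)-\int_0^t\big(\nu AX_N+P_NB(X_N)\big)ds+Z_N(t),\\
Z_N(t)&=\int_0^tP_N\phi(X_N)\,dW+\int_0^tP_Ng(X_N)\,ds .
\end{aligned}
\end{equation}
We call $\mu$ a \emph{Galerkin invariant law} if it is the weak limit on $\H^{-2}$, along a subsequence, of the laws of $X_N(0)$, where the $X_N$ are stationary solutions of \eqref{Gal}. This covers all the laws considered in \cite{O}. We recall the standard energy bound (see \cite[Section 2]{O})
\begin{equation}\label{En}
\nu\,\E\norm{X_N(0)}_1^2\le\bar B_0:=\sup_H\norm{\phi}^2_{\mathcal L_2(U;H)}+\nu^{-1}\sup_H\norm{g}_{-1}^2 .
\end{equation}
We set
$$
\eps=\nu\int_H\norm{x}_1^2\,d\mu(x)\le\bar B_0,\qquad\eta^{-4}=\eps\nu^{-3}.
$$

The \emph{local scale} $\rho(x,\xi)$ of $x\in H$ at the point $\xi$ is the largest $r\in(0,1]$ such that $x$ is smooth on $\B(\xi,r)$ and
\begin{equation}\label{Rho}
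|\nabla^nx|\le\nu\,n!^\sigma r^{-n-1}\quad\text{on }\B(\xi,r),\quad\text{for all }n\ge1 .
\end{equation}
It is $0$ if there is no such $r$. The factor $\nu/r$ is the velocity of an eddy of size $r$ and Reynolds number one. So $\rho$ takes into account the amplitude of the fluctuations as well as their regularity. The function $\rho$ is upper semicontinuous, hence measurable. If \eqref{Rho} holds for $(\xi,r)$ and $|\xi-\xi'|<r$, it holds for $(\xi',r-|\xi-\xi'|)$. Hence $\rho(x,\cdot)$ is $1$-Lipschitz. The \emph{uniform scale} is $\lambda(x)=\min_\xi\rho(x,\xi)$.

Let us now formulate the local energy inequality, with unit viscosity. Consider periodic divergence free fields $u,y\in L^\infty_tL^2\cap L^2_tH^1$, weakly continuous in time, and periodic $q\in L^{3/2}$, $f\in L^1_tL^2$. We say that $(y,q,f)$ is \emph{dissipative for the drift $u$} if, in the sense of distributions,
\begin{gather*}
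\partial_ty+u\cdot\nabla y-\Delta y+\nabla q=f,\\
\partial_t\tfrac{|y|^2}2+\dv\big(u\tfrac{|y|^2}2+qy\big)-\Delta\tfrac{|y|^2}2+|\nabla y|^2\le f\cdot y .
\end{gather*}
Then, for smooth compactly supported $\psi\ge0$ vanishing near the initial time, and for every $t$,
\begin{multline}\label{LEI}
\int\psi|y|^2(t)+2\int^t\!\!\!\int\psi|\nabla y|^2\\
\le\int^t\!\!\!\int|y|^2(\partial_t\psi+\Delta\psi)+(|y|^2u+2qy)\cdot\nabla\psi+2\psi f\cdot y .
\end{multline}
The following operations preserve dissipativity.
\begin{itemize}
\item[(R1)] Replacing $(y,f)$ by $\big(y-h,\,f-(\partial_t+u\cdot\nabla-\Delta)h\big)$, where $h$ is periodic and divergence free, and $h,\nabla h,\nabla^2h,\partial_th$ are bounded.
\item[(R2)] Replacing $(q,f)$ by $(q+q',f+\nabla q')$, where $q'\in L^{3/2}$ is periodic and $\nabla q'\in L^1_tL^2$.
\item[(R3)] The Navier--Stokes scaling, and the translation $\xi\mapsto\gamma(t)+\xi$ along a $C^1$ path. The latter changes the drift into $u-\dot\gamma$.
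\end{itemize}
For (R1), expand $|y-h|^2$ and test the equation with $\psi h$. For (R2), use $\dv(q'y)=\nabla q'\cdot y$. Rule (R3) is a change of variables.

Given $z\in C([0,T];\H^4)$ and an $H$-valued $u$, we call $(u,z)$ a \emph{suitable solution} if $(u-z,\,p,\,\Delta z-u\cdot\nabla z)$ is dissipative for the drift $u$, where $-\Delta p=\dv(u\cdot\nabla u)$. In particular $\partial_tu+Au+B(u)=\partial_tz$. For $z=0$ this is the notion of \cite{CKN}. A similar pathwise definition is used in \cite{FR}.

\section{Local energy inequality for Galerkin limits}

\subsection{Statement of the result}

This section is deterministic.

\begin{Theorem}\label{Suit}
Let $u_N\in C([0,T];P_NH)$ satisfy, for $N$ in an infinite set,
\begin{equation}\label{GalD}
u_N(t)=u_N(0)-\int_0^t\big(Au_N+P_NB(u_N)\big)ds+z_N(t).
\end{equation}
Assume that $(u_N)$ is bounded in $L^\infty(0,T;H)\cap L^2(0,T;\H^1)$, that $u_N\to u$ in $C([0,T];\H^{-1})$, and that $z_N\to z$ in $C([0,T];\H^4)$. Then $(u,z)$ is a suitable solution.
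\end{Theorem}

For $z_N=0$, this says that every weak solution produced by Hopf's method on the torus, with the eigenfunctions in their natural order, is suitable. The proof uses the curvature of the sphere $|k|=\kappa_N$. It does not cover truncation to cubes.

The error in the local energy balance involves only modes at bounded distance from that sphere. The known bound $|\hat u(k)|\lesssim|k|^{-1}$ (see \cite{BC}) allows these modes to carry an energy of order one, which is just too much. We show that they cannot carry more energy than their neighbours do on average.

In the rest of the section, $\kappa=\kappa_N$ is large, $y_N=u_N-z_N$, and constants do not depend on $N$.

\subsection{Energy near the truncation}

\begin{Lemma}\label{Sphere}
Let $M\in L^1(D;\R^{3\times3})$ and $a(k)=|\pi_k\hat M(k)k|^2/|k|^2$. For $\chi\in C_c^\infty(\R)$ with integral one, set
$$
\Sigma(\chi,L)=\sum_{k\ne0}\frac1L\,\chi\Big(\frac{|k|-\kappa}L\Big)\frac{a(k)}{|k|^2}.
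$$
There is a number $\Sigma_*$, depending only on $M$ and $\kappa$, such that for $1\le L\le\kappa^{1/2}$ and large $\kappa$,
$$
|\Sigma(\chi,L)-\Sigma_*|\le C_\chi L\kappa^{-1}\norm{M}_{L^1}^2 .
$$
\end{Lemma}

\begin{proof}
The function $a$ is a finite sum of terms $P(k/|k|)\hat M_{ij}(k)\overline{\hat M_{lm}(k)}$, with $P$ a polynomial. Put $\chi_L=L^{-1}\chi(\cdot/L)$. Up to a constant, such a term contributes $\iint\mathcal N(\xi'-\xi)M_{ij}(\xi)M_{lm}(\xi')\,d\xi\,d\xi'$ to $\Sigma$, where
$$
\mathcal N(\xi)=\sum_{k\neq0}|k|^{-2}\chi_L(|k|-\kappa)P(k/|k|)e^{ik\cdot\xi}.
$$
By the Poisson formula and polar coordinates, $\mathcal N(\xi)=\sum_{n\in\Z^3}\mathcal N_0(\xi+2\pi n)$, with
$$
\mathcal N_0(\xi)=\int\chi_L(r-\kappa)J(r\xi)\,dr,\qquad
J(\xi)=\int_{S^2}P(e)e^{ie\cdot\xi}de=4\pi P(-i\nabla)\frac{\sin|\xi|}{|\xi|}.
$$
Away from $0$, $J$ and $\nabla J$ are finite sums of terms $e^{\pm i|\xi|}|\xi|^{-j}Q(\xi/|\xi|)$, with $j\ge1$ and $Q$ a polynomial. Also $\nabla J$ is bounded. Hence $|\xi||\nabla J(\xi)|\le C$, and so $|J(r\xi)-J(\kappa\xi)|\le C|r-\kappa|/\kappa$ for $r\ge\kappa/2$. This gives
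$$
|\mathcal N_0(\xi)-J(\kappa\xi)|\le C_\chi L/\kappa\quad\text{for all }\xi .
$$
For $|\xi|\ge1$, four integrations by parts in $r$ give $|\mathcal N_0(\xi)|\le C_\chi\kappa^{-1}|\xi|^{-4}$. Therefore $\mathcal N(\xi)=J(\kappa\xi)+O(L/\kappa)$ uniformly on $[-\pi,\pi]^3$. The main term depends neither on $\chi$ nor on $L$.
\end{proof}

\begin{Lemma}\label{Shell}
Let $t_1>0$ and $K\ge1$. Under the assumptions of Theorem \ref{Suit},
$$
\sup_{t\in[t_1,T]}\ \sum_{|k|\ge\kappa-K}|\hat y_N(t,k)|^2\le C\kappa^{-1/2}.
$$
\end{Lemma}

\begin{proof}
Fix $t\ge t_1$. We have
$$
y_N(t)=P_N\Psi+e^{-tA}y_N(0)-\int_0^te^{-(t-s)A}Az_N\,ds,\qquad\Psi=-\int_0^te^{-(t-s)A}B(u_N)\,ds .
$$
The modes $|k|\ge\kappa/2$ of the last two terms of $y_N(t)$ have $L^2$ norm at most $C/\kappa$. It is thus enough to estimate the energy of $\Psi$ in $\kappa-K\le|k|\le\kappa$. Moreover, since $y_N$ is bounded in $H$,
\begin{equation}\label{Thick}
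\sum_{\kappa/2\le|k|<\kappa}|\hat\Psi(k)|^2\le C .
\end{equation}
We apply Lemma \ref{Sphere} to $M=\int_0^t\kappa^2e^{-\kappa^2(t-s)}u_N\otimes u_N\,ds$, which is bounded in $L^1$. We have
$$
\hat\Psi(k)=-i\int_0^t|k|e^{-|k|^2(t-s)}\,\pi_k\,\widehat{u_N\otimes u_N}(s,k)\frac k{|k|}\,ds,
$$
and $\int_0^\infty|\partial_r(re^{-r^2s})|\,ds\le3r^{-2}$. With $L=\kappa^{1/2}$, it follows that
\begin{equation}\label{Freeze}
\Big||\hat\Psi(k)|-\kappa^{-1}a(k)^{1/2}\Big|\le CL\kappa^{-2}\quad\text{if }\big||k|-\kappa\big|\le2L .
\end{equation}
Choose nonnegative $\chi_1,\chi_2\in C_c^\infty(\R)$ of integral one, with $\chi_1>0$ on $[-K,0]$ and $\chi_2$ supported in $(-2,-1)$. A shell of radius about $\kappa$ and width $l\ge1$ contains $O(l\kappa^2)$ lattice points. So \eqref{Thick} and \eqref{Freeze} give
$$
\Sigma(\chi_2,L)\le C(L^{-1}+L^2\kappa^{-2})\le C\kappa^{-1/2}.
$$
By Lemma \ref{Sphere}, $\Sigma(\chi_1,1)\le C\kappa^{-1/2}$ as well. Using \eqref{Freeze} again,
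\[
\sum_{\kappa-K\le|k|\le\kappa}|\hat\Psi(k)|^2\le C\,\Sigma(\chi_1,1)+CL^2\kappa^{-2}\le C\kappa^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{Suit}}

Let $-\Delta p_N=\dv(u_N\cdot\nabla u_N)$. Then
$$
\partial_ty_N+u_N\cdot\nabla y_N-\Delta y_N+\nabla p_N=\Delta z_N-u_N\cdot\nabla z_N+(I-P_N)B(u_N).
$$
By interpolation, $u_N\to u$ in $L^2_tL^2$ and $(u_N)$ is bounded in $L^{10/3}$. Hence $u_N\to u$ in $L^3$ and $p_N\to p$ in $L^{3/2}$, and the equation passes to the limit.

Multiply the equation by $\psi y_N$, where $\psi\ge0$ is smooth, compactly supported in $(0,T)$, and a trigonometric polynomial in $\xi$ with frequencies $|l|\le K$. By strong convergence, and lower semicontinuity of $\iint\psi|\nabla y_N|^2$, the local energy inequality for $\psi$ follows once we show that
$$
\mathcal R_N=\int_0^T\!\!\!\int_D\psi\,y_N\cdot(I-P_N)B(u_N)\longrightarrow0 .
$$
This suffices, because any nonnegative test function is the $C^2$ limit of its Fej\'er means in $\xi$, which are nonnegative.

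Only the modes $|k|\ge\kappa-K$ of $y_N$ contribute to $\mathcal R_N$. Likewise only the modes of $B(u_N)$ in $\mathcal S=\{\kappa\le|k|\le\kappa+K\}$ contribute. By the Cauchy--Schwarz inequality,
$$
|\widehat{B(u_N)}(k)|^2\le C\norm{u_N}_1^2\sum_{m\ne k}|k-m|^{-2}|m|^2|\hat u_N(m)|^2 .
$$
A ball of radius $r\ge1$ contains at most $Cr^2$ lattice points of $\mathcal S$. Therefore $\sum_{k\in\mathcal S\setminus\{m\}}|k-m|^{-2}\le C\ln\kappa$ for $|m|\le\kappa$, and
$$
\sum_{k\in\mathcal S}|\widehat{B(u_N)}(k)|^2\le C\norm{u_N}_1^4\ln\kappa .
$$
With Lemma \ref{Shell} we conclude that
$$
|\mathcal R_N|\le C\kappa^{-1/4}(\ln\kappa)^{1/2}\int_0^T\norm{u_N}_1^2\,dt\longrightarrow0 .
$$
This proves Theorem \ref{Suit}.

\section{Gevrey regularity at the Kolmogorov scale}

\subsection{Statement of the results}

Our assumption on the force is that of \cite{O}.

\begin{Hypothesis}\label{G}
For some $\alpha>0$ and $\beta\in(0,1]$,
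$$
B_0':=\sup_H\norm{\phi}^2_{\mathcal L_2(U;G(\alpha,\beta))}+\sup_H\norm{g}^2_{G(\alpha,\beta)}<\infty .
$$
\end{Hypothesis}

\begin{Theorem}\label{Main}
Assume Hypothesis \ref{G}. There is $K$, depending only on $(\alpha,\beta)$, such that for every $\nu\in(0,1]$ and every Galerkin invariant law $\mu$,
\begin{equation}\label{MainEq}
\eta^{-4}\le\int_H\!\int_D\rho(x,\xi)^{-4}\,d\xi\,d\mu(x)\le K\big(\eta^{-4}+(1+B_0')\nu^{-2}\big).
\end{equation}
If $\phi$ and $g$ are constant and not both zero, then $\nu^{-2}\le K'\eta^{-4}$, where $K'$ depends only on $(\phi,g)$. The middle term of \eqref{MainEq} is then comparable to $\eta^{-4}$, uniformly in $\nu$.
\end{Theorem}

When $g=0$, $\eps$ is bounded independently of $\nu$. The set where $\rho<\theta\nu^{3/4}$ then has mean volume $O(\theta^4)$, uniformly in $\nu$. If $\beta=1$, the velocity is analytic with radius at least $\theta\nu^{3/4}$ at every point outside this set. By \eqref{Rho}, the theorem also bounds the mean of $|\nabla^nx|^{4/(n+1)}$ for every $n\ge1$.

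Here are the consequences for the norms used in \cite{O}.

\begin{Corollary}\label{Glob}
Under the same assumptions, there is $K$ depending only on $(\alpha,\beta,B_0')$ such that
\begin{align}
\int_H\lambda(x)^{-1}\,d\mu(x)&\le K(1+\bar B_0)\nu^{-3},\label{Glob1}\\
\int_H\norm{x}^2_{G(\lambda(x)^\beta/8,\,\beta)}\,d\mu(x)&\le K(1+\bar B_0)\nu^{-1}.\label{Glob2}
\end{align}
Moreover, for $\alpha'>0$ and $0<\beta'<\beta$,
\begin{equation}\label{Glob3}
\int_H\big(\ln^+\norm{x}_{G(\alpha',\beta')}\big)^{\frac1{\beta'}-\frac1\beta}\,d\mu(x)<\infty .
\end{equation}
\end{Corollary}

Theorem 3.2 of \cite{O} provides a function $\alpha_\nu$ such that, for $\gamma<1$,
$$
\int\norm{x}^{2\gamma}_{G(\nu\alpha_\nu,\beta)}d\mu\le K_\gamma(1+\bar B_0)^2\nu^{-7/2},\qquad
\int\alpha_\nu^{-\gamma/2}d\mu\le K_\gamma(1+\bar B_0)\nu^{-5/2}.
$$
Take $\alpha_\nu=\min(\lambda^\beta/(8\nu),\alpha/2)$. Then \eqref{Glob2} gives the first estimate with $\gamma=1$ and $\nu^{-1}$. By \eqref{Glob1}, $\alpha_\nu^{-1}$ has a moment of order $1/\beta\ge1$, instead of order less than $1/2$. The uniform dissipation scale is at least $\nu^3$ if $g=0$, and at least $\nu^4$ in general. The values in \cite{O} are $\nu^{6+\delta}$ (for $g=0$, $\beta=1$) and $\nu^{8/\beta+\delta}$. Thus the scale $\eta^4$ of \cite{DT} holds with the mean dissipation, and with no regularity assumption. Finally, Corollary 3.3 of \cite{O} gives \eqref{Glob3} for exponents less than $\frac\beta2(\frac1{\beta'}-\frac1\beta)$.

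The next result shows that no higher moment of $\rho^{-1}$ is controlled by $\eta$. It also shows that $\rho$ cannot be replaced by $\lambda$ in Theorem \ref{Main}.

\begin{Proposition}\label{Ex}
Let $\phi=0$, $g=(\nu\sin\xi_2,0,\cos\xi_1)$ and $\beta\in(0,1]$. For small $\nu$ there is a Galerkin invariant law $\mu=\delta_{x_\nu}$ such that $c\le\eps\le C$ and
$$
\lambda(x_\nu)\le C\nu^{1/12}\eta,\qquad\int_D\rho(x_\nu,\xi)^{-q}d\xi\ge c_q\,\nu^{-(q-4)/12}\eta^{-q}\quad(q\ge4),
$$
with positive constants independent of $\nu$.
\end{Proposition}

In this example $\rho$ is small because the gradient is large. The example does not contradict exponential decay of the Fourier coefficients beyond $\eta^{-1}$.

For the unforced equations we obtain the strong form of the estimates of \cite{L,CV,VY,Y} on the torus.

\begin{Corollary}\label{Det}
Let $(u,0)$ be a suitable solution on $[0,T]$, for instance a Galerkin limit. There is an absolute constant $C$ such that, for $0<t_1<T$ and $n\ge1$,
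$$
\int_{t_1}^T\!\!\int_D|\nabla^nu|^{\frac4{n+1}}\le Cn^4\Big(\int_0^T\norm{u}_1^2\,dt+T(1+t_1^{-2})\Big).
$$
In particular $\nabla^2u\in L^{4/3}((t_1,T)\times D)$.
\end{Corollary}

\subsection{A local regularity criterion}

Fix a radial $\varphi\in C_c^\infty(\B_1)$, nonnegative and of integral one. Let $S$ be the convolution with $\varphi$, and let $R=I-S$.

\begin{Lemma}\label{Local}
There are $\delta,c_0\in(0,1)$, depending only on $\sigma$, with the following property. Let $u,y,z,F$ be divergence free fields on $[-2,0]\times\R^3$, periodic in $\xi$ with an arbitrary common period. Assume that $z$ and $F$ are continuous, that $\nabla y=\nabla u-\nabla z$, and that $(y,p,F-u\cdot\nabla z)$ is dissipative for the drift $u$. Assume also that
\begin{gather}
Su(t,0)=0\quad\text{for all }t,\label{H1}\\
\int_{-2}^0\int_{\R^3}\frac{|\nabla u|^{9/5}}{(1+|\xi|)^4}\,d\xi\,dt\le\delta^{9/5},\qquad\norm{\nabla u(0)}_{L^1(\B_3)}\le1,\label{H2}\\
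|\nabla^nz|\le\delta\,n!^\sigma,\quad|\nabla^nF|\le\theta(t)\,n!^\sigma\quad(n\ge1),\qquad\norm{\theta}_{L^{9/5}(-2,0)}\le\delta.\label{H3}
\end{gather}
Then $|\nabla^nu(0)|\le n!^\sigma c_0^{-n-1}$ on $\B_{c_0}$ for all $n\ge1$.
\end{Lemma}

Nothing is assumed on the size of the pressure or of the energy. As in \cite{CLM,VY}, we pass to a velocity which depends locally on the vorticity. Step 1 absorbs the cubic terms by interpolation and iteration, in the spirit of \cite{GP,HWZ}. Step 2 adapts the induction of \cite{CKN}. Steps 3 and 4 use Serrin's bootstrap \cite{Se}, shrinking cutoffs as in \cite{T}, and a decreasing Gevrey radius as in \cite{LO}. For local analyticity of regular solutions, see \cite{BGK}.

\begin{proof}
Constants depend only on $\sigma$, and $\delta$ is decreased when necessary. The equation for $y$ reads
\begin{equation}\label{Eqy}
\partial_ty-\Delta y+u\cdot\nabla u+\nabla p=F .
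\end{equation}
Let $\Gamma=1/(4\pi|\xi|)$ and $\Gamma_0=\Gamma-S\Gamma$. By the mean value property, $\Gamma_0$ is supported in $\B_1$. We have $-\Delta\Gamma_0*=R$. The operator $\nabla^2\Gamma_0*$ is bounded on $L^q$ for $1<q<\infty$. Its kernel is $O(|\xi|^{-3})$ and has gradient $O(|\xi|^{-4})$. Set
$$
v=Ry,\qquad b=u-v=Su+Rz,\qquad\zeta=S\curl y,\qquad\varpi=\curl z .
$$
Then
\begin{equation}\label{Id}
\curl y=\curl v+\zeta,\qquad\curl b=\zeta+\varpi,\qquad\zeta=S(\curl v+\zeta).
\end{equation}
By \eqref{Eqy}, $Rp=\Gamma_0*\dv(u\cdot\nabla u)$. Hence $\partial_tv-\Delta v+\Pi(u\cdot\nabla u)=RF$, where
$$
\Pi=R+\nabla\dv\Gamma_0*=\curl\curl\Gamma_0* .
$$
Write $u\cdot\nabla u=u\cdot\nabla v+v\cdot\nabla b+b\cdot\nabla b$. We have $\dv(b\cdot\nabla v)=\dv(v\cdot\nabla b)$. Also, $b\cdot\nabla b-\curl b\times b$ is a gradient, and $\Pi$ annihilates gradients. We obtain
\begin{equation}\label{Eqv}
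\partial_tv+u\cdot\nabla v-\Delta v+\nabla q=f:=f_1-\mathcal K(v\cdot\nabla b),
\end{equation}
where
\begin{gather*}
q=\partial_i\partial_j\Gamma_0*(v_iv_j),\qquad\mathcal K=R+2\nabla\dv\Gamma_0*,\\
f_1=S\dv(u\otimes v)-\Pi(\curl b\times b)+RF .
\end{gather*}
By (R1) with $h=Sy$, and then (R2), the triple $(v,q,f)$ is dissipative for the drift $u$. Finally,
\begin{equation}\label{Eqz}
\partial_t\zeta=\Delta\zeta+S\curl\big(F-\dv(v\otimes v+v\otimes b+b\otimes v)-\curl b\times b\big).
\end{equation}

\medskip\noindent{\bf Step 1: the energy is small.}
For $k\ge1$, let $t_k=-2+1/k$ and
$$
E_k=\sup_{t_k\le t\le0}\int_{\B_{10k}}\big(|v|^2+|\zeta|^2\big)+\int_{t_k}^0\int_{\B_{10k}}|\nabla v|^2 .
$$
In this step, $\lesssim$ hides a factor $Ck^C$. Let $\Omega=\B_{10k+9}$ and
$$
a_k(t)=\norm{\nabla u(t)}_{L^{9/5}(\B_{10k+10})}+\theta(t)+\delta,\qquad
m(t)=\norm{v(t)}_{L^2(\Omega)}+\norm{\zeta(t)}_{L^2(\Omega)} .
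$$
By \eqref{H2} and \eqref{H3}, $\int a_k^{9/5}dt\lesssim\delta^{9/5}$. By \eqref{H1}, \eqref{H3} and the Poincar\'e and Sobolev inequalities,
\begin{equation}\label{Bak}
\norm{b}_{C^3(\Omega)}+\norm{v}_{L^{9/2}(\Omega)}+m\lesssim a_k .
\end{equation}
By \eqref{Id}, $\norm{\zeta}_{C^2(\B_{10k+8})}\lesssim m$ and $\norm{\curl b}_{C^2(\B_{10k+8})}\lesssim m+\delta$. So the product $\curl b\times b$ costs only one factor $a_k$. Using $m^2\lesssim a_km$, we get on $\B_{10k+1}$
\begin{equation}\label{Bf}
\begin{gathered}
\norm{f_1}_{L^\infty}+\norm{\partial_t\zeta}_{L^\infty}+\norm{\mathcal K(v\cdot\nabla b)}_{L^2}\lesssim a_k(1+m),\\
\norm{q}_{L^{3/2}}\lesssim\norm{v}^2_{L^3(\Omega)} .
\end{gathered}
\end{equation}
Take $\psi=1$ on $[t_k,0]\times\B_{10k}$, supported in $(t_{k+1},0]\times\B_{10k+1}$. Apply \eqref{LEI} to $v$, and integrate $\frac d{dt}\int\psi|\zeta|^2$. This gives
$$
E_k\lesssim\int_{t_{k+1}}^0\big(a_km+a_km^2+\norm{v}^3_{L^3(\Omega)}\big)dt .
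$$
Now $\norm{v}_{L^3}^3\le\norm{v}_{L^2}^{6/5}\norm{v}_{L^{9/2}}^{9/5}$, and $m^{4/5}\lesssim a_k^{4/5}$. So the integrand is $\lesssim a_k^{9/5}(m^{1/5}+m^{6/5})$. Since $m^2\le2E_{k+1}$ on $[t_{k+1},0]$,
\begin{equation}\label{Iter}
E_k\le Ck^C\delta^{9/5}(1+E_{k+1})^{3/5}.
\end{equation}
In particular $\ln(1+E_k)\le C\ln(k+1)+\frac35\ln(1+E_{k+1})$. By periodicity, $E_k=O(k^3)$, with a constant depending on the solution. This constant disappears when we iterate, and we find $E_2\le C$. Now use \eqref{Bak}, \eqref{Bf} and \eqref{Iter} with $k=1$. There is a function $a=Ca_1\ge\theta+\delta$ such that, on $(-1,0)$,
\begin{equation}\label{S1}
E_1\le C\delta^{9/5},\qquad\norm{b}_{C^3(\B_{10})}+\norm{f_1}_{L^\infty(\B_{10})}\le a(t),\qquad\norm{a}_{L^{9/5}}\le C\delta .
\end{equation}

\medskip\noindent{\bf Step 2: $v$ is bounded.}
Fix $(t_0,\xi_0)\in[-\frac12,0]\times\B_5$. Let $\dot\gamma=b(t,\gamma)$ and $\gamma(t_0)=\xi_0$. By \eqref{S1}, $\gamma$ stays in $\B_6$ for $-1\le t\le t_0$. We translate along $\gamma$ and move $t_0$ to $0$. The drift becomes $v+\tilde b$, with $|\tilde b|\le Ca(t)|\xi|$ on $\B_2$. Let $r_n=2^{-n}$, $Q_n=(-r_n^2,0]\times\B_{r_n}$ and
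$$
e_n=r_n^{-3}\Big(\sup_{-r_n^2<t\le0}\int_{\B_{r_n}}|v|^2+\iint_{Q_n}|\nabla v|^2\Big).
$$
We claim that $e_n\le\delta$ for all $n\ge1$. By \eqref{S1}, this holds for $n=1,2$, and also $\int_{\B_2}|v|^2\le\delta$ for $-\frac14<t\le0$. Assume the claim up to some $n\ge2$.

Let $\chi_k$ be cutoffs at parabolic scale $r_k$, equal to $1$ on $Q_{k+1}$ and supported in $Q_k$. Set
$$
\Phi=(r_n^2-t)^{-3/2}e^{-|\xi|^2/(4(r_n^2-t))},\qquad\psi=\chi_2\Phi .
$$
Then $\psi\ge cr_n^{-3}$ on $Q_{n+1}$, and $|\partial_t\psi+\Delta\psi|\le C$. Write $\psi=\sum_{k=2}^n\psi_k$, with $\psi_k=(\chi_k-\chi_{k+1})\Phi$ for $k<n$ and $\psi_n=\chi_n\Phi$. Each $\psi_k$ is supported in $Q_k$, and $|\psi_k|+r_k|\nabla\psi_k|\le Cr_k^{-3}$. Since $\dv v=0$, \eqref{LEI} gives, for any functions $q_k(t)$,
\begin{equation}\label{Ind}
e_{n+1}\le C\delta^{9/5}+C\sum_{k=2}^nr_k^{-3}\iint_{Q_k}\Big(\frac{|v|^3+|q-q_k||v|}{r_k}+a|v|^2+|f||v|\Big).
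\end{equation}
The induction hypothesis and the Gagliardo--Nirenberg inequality give
$$
\norm{v}_{L^3(Q_k)}\le C\delta^{1/2}r_k^{5/3}\qquad(1\le k\le n).
$$
For $2\le k\le n$ and $t>-r_k^2$, we also have $\int_{\B_r}|v|^2\le C\delta r^3$ whenever $r_k\le r\le2$. In $q$ and in $\mathcal K(v\cdot\nabla b)$, we separate the contributions of $\B_{2r_k}$ and of its complement. On $\B_{r_k}$, the far part of $q$ has oscillation at most
$$
Cr_k\int_{2r_k<|\xi|<2}|v|^2|\xi|^{-4}\le C\delta .
$$
On the same ball, the far part of $\mathcal K(v\cdot\nabla b)$ is at most
$$
Ca\int_{2r_k<|\xi|<2}|v||\xi|^{-3}\le Cka\,\delta^{1/2}.
$$
The near parts are estimated by the Calder\'on--Zygmund inequality. With a suitable choice of $q_k$, we obtain
$$
\norm{q-q_k}_{L^{3/2}(Q_k)}\le C\delta r_k^{10/3},\qquad\norm{f(t)}_{L^2(\B_{r_k})}\le Ck\,a(t)r_k^{3/2}.
$$
Finally $\int_{-r_k^2}^0a\,dt\le C\delta r_k^{8/9}$ by H\"older's inequality. Inserting these bounds in \eqref{Ind},
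$$
e_{n+1}\le C\delta^{9/5}+C\delta^{3/2}\sum_{k\ge2}\big(r_k+kr_k^{8/9}\big)\le\delta .
$$
This proves the claim. In the original frame, $\int_{\B(\xi_0,r_n)}|v(t_0)|^2\le\delta r_n^3$ for all $n$. By Lebesgue's differentiation theorem,
\begin{equation}\label{S2}
|v|\le C\delta^{1/2}\quad\text{on }[-\tfrac12,0]\times\B_5 .
\end{equation}

\medskip\noindent{\bf Step 3: the enstrophy is small.}
Let $w=\curl y$. Then
$$
\partial_tw-\Delta w=\curl F-\curl\dv(u\otimes u),\qquad-\Delta(u-z)=\curl w .
$$
The field $b$ is bounded, with a bound depending on the solution. So $u$ is bounded on the cylinder of \eqref{S2}. If $u\in L^2_tH^j_{loc}$ there, with $j\ge1$, then $u\otimes u\in L^2_tH^j_{loc}$. The first equation then gives $w\in L^2_tH^j_{loc}\cap C_tH^{j-1}_{loc}$, and the second gives $u\in L^2_tH^{j+1}_{loc}$. By induction, $w\in C((-\frac12,0];H^j_{loc}(\B_5))$ for all $j$. This justifies the computations below.

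For any decomposition $u=v'+h$ into divergence free fields,
\begin{equation}\label{Eqw}
\partial_tw+h\cdot\nabla w-\Delta w=\dv\mathcal G+\mathcal F,
\end{equation}
where $(\dv\mathcal G)_i=\partial_j(w_jv_i'-v_j'w_i)$ and
$$
\mathcal F=w\cdot\nabla h+\varpi\cdot\nabla u-u\cdot\nabla\varpi+\curl F .
$$
First take $v'=v$ and $h=b$. Let $\psi=\psi_0(t)\,\psi_1\big(|\xi|+\int_{-1/2}^ta\big)$. Here $\psi_0\ge0$ vanishes near $-\frac12$ and equals $1$ on $[-\frac14,0]$. The function $\psi_1$ is nonincreasing, equals $1$ on $[0,4]$ and vanishes beyond $\frac92$. Since $|b|\le a$, we have $(\partial_t+b\cdot\nabla)\psi\le C$. Testing \eqref{Eqw} with $\psi^2w$ and using \eqref{S2},
\begin{multline*}
\frac d{dt}\norm{\psi w}_{L^2}^2+\norm{\psi\nabla w}_{L^2}^2\\
\le C\big(a+\norm{w}^2_{L^2(\B_5)}+\norm{\nabla v}^2_{L^2(\B_5)}\big)\big(1+\norm{\psi w}_{L^2}^2\big).
\end{multline*}
By \eqref{Id} and \eqref{S1}, the first factor on the right has integral at most $C\delta$. Set $d(t)=\norm{w(t)}^2_{H^1(\B_3)}$. Gronwall's lemma gives
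\begin{equation}\label{S3}
\sup_{-1/4\le t\le0}\norm{w}^2_{L^2(\B_3)}+\int_{-1/4}^0d(t)\,dt\le C\delta .
\end{equation}

\medskip\noindent{\bf Step 4: the Gevrey bound.}
For $t\in[-\frac14,0]$, we now use \eqref{Eqw} with $v'=\curl\Gamma*(1_{\B_3}w)$ and $h=u-v'$. By \eqref{S3}, $\norm{\nabla v'}_{L^2}+\norm{v'}_{L^6}\le C\delta^{1/2}$. In $\B_3$ we have $-\Delta v'=\curl w$, so $h-z$ is harmonic there. Moreover $\norm{h}_{L^1(\B_3)}\le C(a+\delta^{1/2})$. We apply the interior estimates for harmonic functions to $h-z+z(t,0)$, and use \eqref{H3}. With $\bar a=C(a+\delta^{1/2})\ge a$, this gives
$$
|\nabla^nh|\le\bar a(t)\,C^nn!^\sigma\quad\text{on }\B_2\quad(n\ge0),\qquad\Lambda(t):=\int_{-1/4}^t\bar a\le C\delta^{1/2}.
$$
We shall choose $\tau>0$ small and $K$ large, and then $\delta$ small. Define
$$
\chi(t,\xi)=\tau\,(t+\tfrac14)\,e^{-K\Lambda(t)}\big(1-\Lambda(t)-|\xi|\big)_+ .
$$
Since $|h|\le\bar a$,
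\begin{equation}\label{Chi}
0\le\chi\le\tau,\qquad|\nabla\chi|\le\tau,\qquad(\partial_t+h\cdot\nabla)\chi\le\tau-K\bar a\chi .
\end{equation}
Fix an integer $N$. With the convention $\chi^0=1$, set
$$
[f]_{n,q}=n!^{-\sigma}\norm{\chi^n\nabla^nf}_{L^q(\B_2)},\qquad[f]_n=[f]_{n,2},\qquad\tn{f}_q^2=\sum_{n=0}^N(n+1)^2[f]_{n,q}^2 .
$$
In the four estimates which follow, $\tau$ is small and $C$ is independent of $N,\tau,K,\delta$.

(i) Let $1/q=1/q_1+1/q_2$. Leibniz' rule gives $[ff']_{n,q}\le\sum_j[f]_{j,q_1}[f']_{n-j,q_2}$. We have $n+1\le(j+1)+(n-j+1)$ and $\sum_{n\le N}[f]_{n,q}\le C\tn f_q$. Hence
$$
\tn{ff'}_q\le C\tn f_{q_1}\tn{f'}_{q_2}.
$$

(ii) For $n\ge1$, Sobolev's inequality for $\chi^n\nabla^nf$ gives $[f]_{n,6}\le C([\nabla f]_n+[\nabla f]_{n-1})$. Hence
$$
\tn f_6\le C\big(\tn{\nabla f}_2+\norm f_{L^6(\B_2)}\big).
$$

(iii) For $n\ge1$, test $-\Delta\nabla^nv'=\curl\nabla^nw$ with $\chi^{2n}\nabla^nv'$, and integrate by parts on both sides. This gives $[\nabla v']_n\le C[w]_n+C\tau[\nabla v']_{n-1}$. Together with (ii),
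$$
\tn{\nabla v'}_2+\tn{v'}_6\le C\big(\tn w_2+\delta^{1/2}\big).
$$

(iv) Since $\chi\le\tau$,
$$
[h]_{n,\infty}+[\nabla h]_{n,\infty}+[\curl F]_{n,\infty}\le C2^{-n}\bar a,\qquad[\varpi]_{n,\infty}+[\nabla\varpi]_{n,\infty}\le C2^{-n}\delta .
$$

Let $Y=\sum_{n=1}^N(n+1)^2[w]_n^2$ and $\mathcal D=\sum_{n=1}^N(n+1)^2[\nabla w]_n^2$. By \eqref{S3} and (ii),
$$
\tn w_2^2\le Y+C\delta,\qquad\tn w_3^2\le C\tn w_6^2\le C(\mathcal D+d).
$$
Then (i), (iii) and (iv) give
\begin{equation}\label{GF}
\tn{\mathcal G}_2^2\le C(Y+\delta)(\mathcal D+d),\qquad\tn{\mathcal F}_2\le C\bar a\,(1+Y^{1/2}).
\end{equation}
We also need the commutator with the drift. Since $\binom n{n+1-i}\le i\binom ni$,
\begin{align*}
n!^{-\sigma}\big\Vert\chi^n\big(\nabla^n(h\cdot\nabla w)-h\cdot\nabla\nabla^nw\big)\big\Vert_{L^2}
&\le\sum_{i=1}^ni\,[\nabla h]_{n-i,\infty}[w]_i\\
&\le C\bar a\sum_{i=1}^n2^{i-n}i\,[w]_i .
\end{align*}
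For $n\ge1$, apply $\nabla^n$ to \eqref{Eqw} and test with $n!^{-2\sigma}\chi^{2n}\nabla^nw$. We use \eqref{Chi} and
$$
n\,n!^{-\sigma}\norm{\chi^{n-1}\nabla^nw}_{L^2(\B_2)}\le[\nabla w]_{n-1}.
$$
After Young's inequality, we obtain
\begin{multline*}
\frac d{dt}[w]_n^2+[\nabla w]_n^2+2Kn\bar a[w]_n^2\\
\le C\tau^2[\nabla w]_{n-1}^2+C[\mathcal G]_n^2+2[\mathcal F]_n[w]_n+C\bar a[w]_n\sum_{i=1}^n2^{i-n}i\,[w]_i .
\end{multline*}
Multiply by $(n+1)^2$ and sum over $1\le n\le N$. Since $n/i\le1+n-i$, the last term contributes at most $C\bar a\sum n(n+1)^2[w]_n^2$. We fix $K$ so that it is absorbed on the left. By \eqref{GF},
$$
Y'+\mathcal D\le C(\tau^2+\delta+Y)(\mathcal D+d)+C\bar a(1+Y),\qquad Y(-\tfrac14)=0 .
$$
Fix $\tau$ with $3C\tau^2\le1$, and let $\delta\le\tau^2$. As long as $Y\le\tau^2$, we have $Y'\le d+C\bar a$, and hence $Y\le C\delta^{1/2}$. If $\delta$ is small, this is less than $\tau^2$. By continuity $Y(0)\le\tau^2$, for every $N$.

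For small $\delta$ we have $\chi(0,\cdot)\ge\tau/20$ on $\B_{1/2}$. By (iii) and Sobolev's embedding, $|\nabla^nv'(0)|\le C^nn!^\sigma$ on $\B_{1/2}$ for $n\ge1$. At time $0$, $\nabla(h-z)$ is harmonic in $\B_3$, and its $L^1$ norm is at most $C$ by \eqref{H2}. So $h(0)$ satisfies the same bounds. Therefore $u(0)=v'(0)+h(0)$ does too, and the lemma follows.
\end{proof}

\subsection{Estimate for a single solution}

In this subsection $\rho$ is defined with $\nu=1$.

\begin{Proposition}\label{Path}
There are $r_*\in(0,\frac12]$ and $C$, depending only on $(\alpha,\beta)$, with the following property. Let $(u,z)$ be a suitable solution on $[0,T]$ with $z\in C([0,T];G(\alpha,\beta))$. Set
$$
\osc(t,r)=\sup_{t-2r^2\le s\le t}\norm{z(s)-z(t)}_{G(\alpha,\beta)} .
$$
If $0<r_0\le r_*$ and $2r_0^2\le t_1<T$, then
$$
\int_{t_1}^T\!\!\int_D\rho(u(t),\xi)^{-4}d\xi\,dt\le C\Big(\int_0^T\norm u_1^2\,dt+\frac T{r_0^4}+\sum_{j\ge0}\int_{t_1}^T\osc(t,2^{-j}r_0)^2dt\Big).
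$$
\end{Proposition}

\begin{proof}
Let $r\le r_0$ and $(t_0,\xi_0)\in[t_1,T]\times D$. Following \cite{V}, let $\gamma$ solve
$$
\dot\gamma(t)=\int\varphi(\xi)\,u(t,\gamma(t)+r\xi)\,d\xi,\qquad\gamma(t_0)=\xi_0 .
$$
The vector field is continuous in time, smooth in space and divergence free. Hence $\xi_0\mapsto\gamma(t)$ preserves the measure of the torus. For periodic $f\ge0$, and with $t=t_0+r^2s$, define
$$
\mathcal A_rf(t_0,\xi_0)=\int_{\R^3}\Big(f(t_0,\xi_0+r\xi)+\int_{-2}^0f(t,\gamma(t)+r\xi)\,ds\Big)\frac{d\xi}{(1+|\xi|)^4}.
$$
Then $\mathcal A_r1=C_0$ is an absolute constant. By Fubini's theorem,
\begin{equation}\label{Avg}
\int_{t_1}^T\!\!\int_D\mathcal A_rf\le C_0\int_0^T\!\!\int_Df .
\end{equation}
Let $\Theta=|u|+|\nabla u|$. We claim that, for a small $c_1=c_1(\alpha,\beta)$, the conditions
\begin{equation}\label{Good}
\mathcal A_r(\Theta^{9/5})(t_0,\xi_0)\le(c_1r^{-2})^{9/5},\qquad\osc(t_0,r)\le c_1r^{-2}
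\end{equation}
imply $\rho(u(t_0),\xi_0)\ge c_0r$. To see this, set
\begin{gather*}
\tilde u(s,\xi)=r\big(u(t,\gamma(t)+r\xi)-\dot\gamma(t)\big),\qquad\tilde z(s,\xi)=r\big(z(t)-z(t_0)\big)(\gamma(t)+r\xi),\\
\tilde y=\tilde u+r\dot\gamma-\tilde z,\qquad F=\Delta\tilde z-r\dot\gamma\cdot\nabla\tilde z .
\end{gather*}
Apply (R1) with $h=-z(t_0)$, and then (R3). This shows that $(\tilde y,\tilde p,F-\tilde u\cdot\nabla\tilde z)$ is dissipative for the drift $\tilde u$, where $\tilde p$ is the rescaled pressure.

Condition \eqref{H1} holds by the choice of $\gamma$. Since $\nabla\tilde u=r^2\nabla u$, \eqref{H2} follows from \eqref{Good}. By \eqref{Emb}, $|\nabla^n\tilde z|\le(L_0r)^{n+1}n!^\sigma\osc(t_0,r)$. If $4^\sigma L_0r_*\le1$, we deduce for $n\ge1$ that
$$
|\nabla^n\tilde z|\le Cc_1n!^\sigma,\qquad|\nabla^nF|\le Cc_1(1+r^2|\dot\gamma|)\,n!^\sigma .
$$
By \eqref{Good}, the norm of $r^2\dot\gamma$ in $L^{9/5}(ds)$ is at most $Cc_1$. So \eqref{H3} holds. Lemma \ref{Local} now gives the claim.

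Choose $c_2>0$ with $2C_0c_2^{9/5}=c_1^{9/5}$. If the first condition in \eqref{Good} fails, then
$$
\mathcal A_r\big(\Theta^{9/5}1_{\{\Theta>c_2r^{-2}\}}\big)>\tfrac12(c_1r^{-2})^{9/5}.
$$
By \eqref{Avg} and Chebyshev's inequality, the subset of $[t_1,T]\times D$ where $\rho<c_0r$ has measure at most
$$
Cr^{18/5}\int_0^T\!\!\int_D\Theta^{9/5}1_{\{\Theta>c_2r^{-2}\}}+Cr^4\int_{t_1}^T\osc(t,r)^2dt .
$$
Let $r_j=2^{-j}r_0$. We have
$$
\rho^{-4}\le Cr_0^{-4}+C\sum_{j\ge0}r_j^{-4}1_{\{\rho<c_0r_j\}},\qquad
\sum_{j\ge0}r_j^{-2/5}1_{\{\Theta>c_2r_j^{-2}\}}\le C\Theta^{1/5}.
$$
The second inequality is where we need $9/5<2$. Since $\int_D\Theta^2\le4\norm u_1^2$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}

The case $n=1$ of \eqref{Rho} gives $|\nabla x|^2\le\nu^2\rho^{-4}$. This is the lower bound in \eqref{MainEq}.

For the upper bound, consider the solutions $X_N$ which define $\mu$, on the interval $I=[0,2/\nu]$. By \eqref{En}, It\^o's formula and the Burkholder--Davis--Gundy inequality,
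\begin{gather}
\E\Big(\sup_I\norm{X_N}_0^2+\int_I\norm{X_N}_1^2dt\Big)\le C_\nu,\label{P1}\\
\E\sup_{t-l\le s\le t}\norm{Z_N(s)-Z_N(t)}^2_{G(\alpha,\beta)}\le CB_0'(l+l^2).\label{P2}
\end{gather}
Similarly, $\E\norm{Z_N(t)-Z_N(s)}^4_{G(\alpha,\beta)}\le C_\nu|t-s|^2$. The embedding $G(\alpha,\beta)\subset G(\alpha/2,\beta)$ is compact. So by Kolmogorov's criterion, $(Z_N)$ is tight in $C(I;G(\alpha/2,\beta))$. By \eqref{Gal}, $X_N-Z_N$ is Lipschitz in $\H^{-3}$, with constant at most $C(1+\sup_I\norm{X_N}_0^2)$. With \eqref{P1}, it follows that $(X_N)$ is tight in $C(I;\H^{-1})$.

By Skorokhod's theorem, we may assume that a subsequence of $(X_N,Z_N)$ converges almost surely in these spaces to some $(X,Z)$. The first line of \eqref{Gal} is a pathwise identity, so it is preserved. The law of $X(t)$ is $\mu$ for every $t$. By Fatou's lemma, \eqref{P2} holds for $Z$ in the norm of $G(\alpha/2,\beta)$. Again by Fatou's lemma, for almost every sample there is a further subsequence along which the quantity inside \eqref{P1} is bounded.

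The functions $u_N(t)=\nu^{-1}X_N(t/\nu)$ and $z_N(t)=\nu^{-1}Z_N(t/\nu)$ satisfy \eqref{GalD} on $[0,2]$. By Theorem \ref{Suit}, the pair
$$
u(t)=\nu^{-1}X(t/\nu),\qquad z(t)=\nu^{-1}Z(t/\nu)
$$
is almost surely a suitable solution. The local scale of $u(t)$ with viscosity $1$ equals the local scale of $X(t/\nu)$ with viscosity $\nu$.

Apply Proposition \ref{Path} with $\alpha/2$ in place of $\alpha$, and with $T=2$, $t_1=1$, $r_0=r_*\nu^{1/2}$. Take expectations. The left-hand side becomes $\int_H\int_D\rho^{-4}\,d\xi\,d\mu$. On the right, $\E\norm{u(t)}_1^2=\eta^{-4}$ and $r_0^{-4}=C\nu^{-2}$. By \eqref{P2},
$$
\sum_{j\ge0}\E\osc(t,r_j)^2\le CB_0'\nu^{-2}\sum_{j\ge0}\Big(\frac{r_j^2}\nu+\frac{r_j^4}{\nu^2}\Big)\le CB_0'\nu^{-2}.
$$
This proves \eqref{MainEq}.

Suppose finally that $\phi$ and $g$ are constant and not both zero. Choose an eigenfunction $e$ of $A$ such that $\phi^*e\ne0$ or $(g,e)\ne0$. Then
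$$
(Z(1),e)=(X(1)-X(0),e)+\int_0^1\big(\nu(X,Ae)-(X\otimes X,\nabla e)\big)dt .
$$
The left-hand side is Gaussian, with mean $(g,e)$ and variance $\norm{\phi^*e}_U^2$. Its absolute value therefore has a positive expectation independent of $\nu$. The right-hand side has $L^1$ norm at most $C_e(m^{1/2}+m)$, where $m=\int\norm x_0^2\,d\mu$. Hence $m\ge1/K'$. Since $m\le\nu^2\eta^{-4}$, the proof is complete.

\subsection{Proof of Corollaries \ref{Glob} and \ref{Det}}

Let $\mathcal J(x)=\int_D\rho(x,\xi)^{-4}d\xi$. By Theorem \ref{Main}, $\int\mathcal J\,d\mu\le K(1+\bar B_0)\nu^{-3}$.

Since $\rho(x,\cdot)$ is $1$-Lipschitz, $\lambda=0$ implies $\mathcal J=\infty$. If $\lambda>0$, then $\rho\le2\lambda$ on a ball of radius $\lambda$. In both cases
\begin{equation}\label{LJ}
\lambda^{-1}\le4\mathcal J,
\end{equation}
which gives \eqref{Glob1}.

By \eqref{Rho} and $(n+1)!\le2^nn!$, we have
$$
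\norm x_{n+1}^2\le\nu^2n!^{2\sigma}(2^\sigma/\lambda)^{2n}\mathcal J,\qquad n\ge0 .
$$
Put $s_k=(2^{-\sigma-1}\lambda|k|)^\beta\ge\lambda^\beta|k|^\beta/4$. Summing over $n$,
$$
\sum_k|k|^2|\hat x(k)|^2\sum_{n\ge0}\Big(\frac{s_k^n}{n!}\Big)^{2\sigma}\le\frac43\,\nu^2\mathcal J .
$$
Since $\sup_ns^n/n!\ge\frac12e^{s/2}$, the inner sum is at least $4^{-\sigma}e^{s_k}$. Therefore $\norm x^2_{G(\lambda^\beta/8,\beta)}\le C\nu^2\mathcal J$, which gives \eqref{Glob2}.

As in \cite{O}, Young's inequality gives $\alpha'|k|^{\beta'}\le\frac18\lambda^\beta|k|^\beta+C\lambda^{-\beta\beta'/(\beta-\beta')}$. Hence
$$
\ln^+\norm x_{G(\alpha',\beta')}\le C\lambda^{-\beta\beta'/(\beta-\beta')}+\ln^+\norm x_{G(\lambda^\beta/8,\beta)},
$$
and \eqref{Glob3} follows from \eqref{Glob1} and \eqref{Glob2}.

For Corollary \ref{Det}, apply Proposition \ref{Path} with $z=0$, $\alpha=\beta=1$ and $r_0=\min(r_*,(t_1/2)^{1/2})$. By \eqref{LJ}, $u(t)$ is smooth on the whole torus for almost every $t$. By \eqref{Rho}, $|\nabla^nu|^{4/(n+1)}\le n^4\rho^{-4}$, and the result follows.

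\subsection{Proof of Proposition \ref{Ex}}

The example is a classical critical layer. By the Lax--Milgram lemma, there is a unique $2\pi$-periodic solution of
\begin{equation}\label{Lay}
i\sin(s)f+\nu f-\nu f''=1 .
\end{equation}
The field
$$
x_\nu=\big(\sin\xi_2,\ 0,\ \mathrm{Re}(e^{i\xi_1}f(\xi_2))\big)
$$
is a steady solution of \eqref{NS0}. Consider those $N$ for which $P_N$ contains complete eigenspaces. The Galerkin approximations of \eqref{Lay} give steady solutions of \eqref{Gal}, and they converge to $x_\nu$ by C\'ea's lemma. So $\delta_{x_\nu}$ is a Galerkin invariant law.

Let $\ell=\nu^{1/3}$. Choose an even $\psi_0\in C_c^\infty(-1,1)$, equal to $1$ near $0$ and with zero integral. Set
$$
\psi(s)=\sum_{j\in\Z}\psi_0\Big(\frac{s-j\pi}\ell\Big),\qquad h=\frac{1-\psi}{\sin s}.
$$
The function $h$ is smooth and odd, and $\norm h_{H^1}\le C\ell^{-3/2}$. Since $\psi_0$ has zero integral, $|\int\psi f|\le C\ell^{3/2}\norm{f'}_{L^2}$. Testing \eqref{Lay} with $h$ therefore gives
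$$
\Big|\int f\Big|\le\Big|\int\psi f\Big|+\nu\norm h_{H^1}\norm f_{H^1}\le C\nu^{1/2}\norm f_{H^1}.
$$
Testing with $\bar f$ gives $\nu\norm f_{H^1}^2=\mathrm{Re}\int f$. Hence $\norm f_{H^1}\le C\nu^{-1/2}$, and $\eps\le C$.

Now test \eqref{Lay} with $\psi_1(s/\ell)$, where $\psi_1\in C_c^\infty(-1,1)$ is even and has integral one. By parity, we may replace $f$ by $f-f(0)$ in the first term. We obtain
$$
\ell\le C(\ell^2+\nu/\ell)\int_{-\ell}^\ell|f'|+C\nu\ell\norm f_{L^\infty}\le C\ell^2\int_{-\ell}^\ell|f'|+C\nu^{1/2}\ell .
$$
So for small $\nu$, the average of $|\nabla x_\nu|$ over the slab $|\xi_2|<\ell$ is at least $c\nu^{-2/3}$. By Jensen's inequality, $\eps\ge c\nu\cdot\ell\cdot\nu^{-4/3}=c$. Thus $\eta$ is comparable to $\nu^{3/4}$. Since $\rho^{-2}\ge|\nabla x_\nu|/\nu$, we also get
$$
\lambda(x_\nu)\le C\nu^{5/6},\qquad\int_D\rho^{-q}d\xi\ge c_q\,\nu^{\frac13-\frac{5q}6}\quad(q\ge4).
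$$
These are the announced bounds.

\end{document}
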